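\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}

\begin{document}

\title{Off-diagonal disorder cannot localize the band center exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We consider the Anderson Hamiltonian on the hypercubic lattice with
  independent, identically distributed hopping elements, real or
  complex. For every dimension and every bounded H\"older continuous
  distribution, however broad, we prove that exponential dynamical
  localization fails in every energy window around the band center.
  The fractional moments of the Green function at $E=0$ obey a
  power-law lower bound that does not depend on the disorder. The decay
  length of averaged wave packets diverges at least like a power of a
  logarithm as energy and diagonal disorder tend to zero. The proof
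  combines a parity argument on tori of odd size with a repulsion
  between approximate zero modes on opposite sublattices.
\end{abstract}

\maketitle

\noindent{\bf Introduction.}
Whether random hopping alone can localize an electron at the band
center is an old question. Its standard setting is the Hamiltonian
\begin{equation}
  H=H_0+V,\qquad
  H_0=\sum_{x\in\mathbb{Z}^d}\sum_{j=1}^d
  \big(t_{x,j}\,|x\rangle\langle x+e_j|+{\rm h.c.}\big),\qquad
  V=\sum_x\epsilon_x|x\rangle\langle x| .
\end{equation}
All random variables are independent, and the $\epsilon_x$ are uniform
in $[-W/2,W/2]$. The $t_{x,j}$ have a common distribution with
\begin{equation}
\label{eq-law}
  |t|\le 1,\qquad \Pro(|t-z|\le s)\le C_0s^\kappa
  \quad\mbox{for all } z\in\mathbb{C},\ s>0,
\end{equation}
where $0<\kappa\le1\le C_0$. Up to the unit of energy, this covers box
distributions of any center, logarithmic disorder of any width, and the
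random flux model. $H_0$ is chiral: it only connects the even
sublattice $A$ with the odd sublattice $B$.

Transfer-matrix data of Biswas et al.\ \cite{Bis00} and Eilmes et al.\
\cite{Eil98} indicate that in 2D the states at $E=W=0$ are critical for
strip widths $M$ up to $180$. In 3D, off-diagonal disorder was found
too weak to localize all states \cite{Cai99}. The perturbative sigma
model supports the 2D result \cite{Gad93}. Chiral symmetry is
nevertheless not sufficient, since vortices, dimerization and bond
dilution can produce insulators \cite{Kon12,Mot02,Nay24}. Arguments of
Lieb-Schultz-Mattis type suggest that translation invariance of the
ensemble is the missing ingredient \cite{Ful14,Kim18,MaW23}. On this
basis Panahi et al.\ \cite{Pan26} predict critical correlations for
random hopping, and stress that they have no proof.

Rigorous results exist for chains and strips \cite{Sha21,Mar26} and for
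the band edges \cite{Erd11}. The known proofs of delocalization in
$d\ge2$ treat other situations, such as the jump of a Hall conductance
\cite{Ger07} or weak diagonal disorder in $d\ge3$ \cite{OAI26}. We know
of no proof that excludes exponential localization at the band center
of $H_0$ for $d\ge2$. Here we give one for all $d$ and all
distributions (\ref{eq-law}).

We measure localization by the Green function and by the largest
amplitude that a wave packet ever has at a given site,
\begin{equation}
  Q(x,y)=\sup_{\tau\in\mathbb{R}}
  \big|\langle x|e^{-i\tau H}P_I|y\rangle\big|=Q(y,x),\qquad
  T_x(r)=\sum_{y:\,|y-x|\ge r}Q(x,y).
\end{equation}
Here $P_I$ is the spectral projection of $H$ onto
$I=\{\delta<|E|\le E_0\}$, with $\delta\ge0$ and an arbitrary fixed
$E_0>0$. Exponential dynamical localization means that $\Ex\,Q(0,y)$
decays exponentially. We write $|x|$ for the maximum norm,
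$\Lambda_L(x)=\{y:|y-x|\le L\}$ and $\Lambda_L=\Lambda_L(0)$. The
positive constants $c,C$ may change from line to line, but never depend
on $L$, $\delta$ or $W$. From Eq.\ (\ref{eq-law}) we have, for
$p\neq0$ and any $q$,
\begin{equation}
\label{eq-anti}
  \Pro\big(|pt+q|\le s|p|\big)\le C_0s^\kappa,\qquad
  \Ex\log|pt+q|\ge\log|p|-C ,
\end{equation}
and the same holds for $\bar t$.

\medskip
\noindent{\bf Odd system sizes and the Green function.}
A bipartite sample with an odd number of sites has a state at $E=0$
\cite{Inu94}. This alone says nothing about the bulk, because the state
may be bound to the boundary \cite{Bro02}. We therefore use a torus of
odd size with twisted boundary conditions. It has no boundary, and
locally it looks like $\mathbb{Z}^d$.

{\it Lemma 1.} For each $L\ge1$ the following event ${\cal E}_L$ has
probability at least $3^{-d}$. There are a site $x\in\Lambda_L$ and a
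vector $\psi$ supported in $\Lambda_L(x)$ such that
$|\psi|\le\psi(x)=1$ and $(H_0\psi)(y)=0$ for $|y-x|<L$.

{\it Proof.} Take independent hopping elements on the torus of side
$6L+3$. Let $H_0(k)$ be the Hamiltonian with each $t_{x,j}$ replaced by
$e^{ik}t_{x,j}$. Its determinant is real and continuous in $k$. Since
$H_0(\pi)=-H_0(0)$ and the number of sites is odd, the determinant
vanishes for some $k$. Let $\phi$ be a null vector, with largest
modulus at $x$.

The torus is tiled by $3^d$ cubes $\Lambda_L(z)$, and one of them
contains $x$. On the corresponding cube $\Lambda_{2L}(z)$, the gauge
transformation $\psi(y)=e^{ik(y_1+\dots+y_d)}\phi(y)$ removes the
phases. We normalize $\psi$ and restrict it to $\Lambda_L(x)$. The
event ${\cal E}_L$ depends only on the bonds in $\Lambda_{2L}$, and we
have shown that one of $3^d$ copies of it always occurs. $\square$

Note that $H_0\psi$ is supported on the shell $L\le|y-x|\le L+1$, where
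its modulus is at most $2d$. We also need a bound on the density of
states, which follows from the argument of Craig and Simon
\cite{Cra83}.

{\it Lemma 2.} For $0<s\le1/4$ and $W\le s$ we have
$\Ex\,\|P_{[-s,s]}|x\rangle\|^2\le C/|\log s|$.

{\it Proof.} On a cube of even side with $n$ sites,
$|\det H_0|=|\det D|^2$, where $D$ is the block of $H_0$ that maps $A$
to $B$. Applying Eq.\ (\ref{eq-anti}) successively to the bonds of a
dimer covering gives $\Ex\log|\det D|\ge-Cn$. All eigenvalues have
modulus at most $2d$, so the mean number of them in $(-3s,3s)$ is at
most $Cn/|\log s|$. This also bounds the mean number of eigenvalues of
$H$ in $(-2s,2s)$. Now let $n\to\infty$ and use the weak convergence of
the density of states. $\square$

In particular $H_0$ has almost surely no kernel. Let
$G_s=(H_0-is)^{-1}$.

{\it Theorem 1.} For all $L\ge1$ and $0<p\le1$,
\begin{equation}
\label{eq-green}
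  \liminf_{s\downarrow0}\sum_{L\le|y|\le L+1}\Ex\,|G_s(0,y)|^p
  \ \ge\ (2d)^{-p}\,(6L+3)^{-d}.
\end{equation}

{\it Proof.} On ${\cal E}_L$ we write $\psi=G_sH_0\psi-isG_s\psi$. The
last term tends to zero because $H_0$ has no kernel. Evaluating at $x$,
we find that the sum of $|G_s(x,y)|$ over the shell is at least
$1/(2d)-o(1)$. Now use $\sum|G_s|^p\ge(\sum|G_s|)^p$, sum over all
$x\in\Lambda_L$, and apply Fatou's lemma and translation invariance.
$\square$

Thus the fractional-moment criterion for localization \cite{Aiz93}
always fails at $E=0$. The argument also applies to any finite sample
that contains $\Lambda_{2L+1}$ and has an invertible $H_0$, whatever
its boundary conditions and whether its width is odd or even. With
probability at least $3^{-d}$, it has $|H_0^{-1}(x,y)|\ge cL^{1-d}$ for
some $x\in\Lambda_L$ and $|y-x|\ge L$.

\medskip
\noindent{\bf Repulsion of approximate zero modes.}
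Theorem 1 does not yet exclude localized dynamics. The density of
states can be singular at $E=0$ \cite{Gad93,Mot02}, so the Green
function might be large merely because well localized states have very
small energies. Such a state would give approximate zero modes on both
sublattices at nearly the same place. We now show that this does not
happen. Fix $\alpha$ and set
\begin{equation}
\label{eq-scales}
  \frac{2d}{2d+1}<\alpha<1,\qquad m=L^\alpha,\qquad \eta=e^{-m},\qquad
  R=\lfloor m/\log^2L\rfloor .
\end{equation}

{\it Lemma 3.} With probability tending to $1$ as $L\to\infty$, there
are no vectors $\psi_A,\psi_B$, supported in $A\cap\Lambda_{2L}$ and
$B\cap\Lambda_{2L}$, and sites $a_0,b_0$ such that
\begin{equation}
\label{eq-pair}
  \|\psi_{A,B}\|\le1,\qquad \|H_0\psi_{A,B}\|\le2\eta,\qquad
  |\psi_A(a_0)|,\ |\psi_B(b_0)|\ge L^{-3d},\qquad |a_0-b_0|\le R .
\end{equation}

The proof is guided by the relation between random hopping and optimal
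dimer coverings found by Motrunich, Damle and Huse \cite{Mot02}. From
the two modes we construct a potential $u$, an analogue of the dual
variables in a matching problem. It has to drop by about $m$ across a
large surface. We then show that translation invariance of the ensemble
forbids such a drop. Throughout, $L$ is large.

{\it Step 1: an auxiliary matrix.} We embed $\Lambda_{2L+1}$ in a torus
of side $6L$, with new independent hopping elements on the other bonds.
Each sublattice has $N=(6L)^d/2$ sites. A pair $e=(a,b)\in A\times B$
is called short if it is a lattice bond and long otherwise. Define the
$N\times N$ matrix $X_{ba}=k_ez_e$ as follows. For short pairs $k_e=1$
and $z_e=(H_0)_{ba}$. For long pairs $k_e=\eta$ and the $z_e$ are new
independent variables, uniform in $[-1,1]$.

All $z_e$ are independent and satisfy Eq.\ (\ref{eq-anti}), so almost
surely no minor of $X$ vanishes. Let $Y=X^{-1}$. The matrix $X$ differs
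from the block $D$ of $H_0$ by at most $N\eta$ in norm.

{\it Step 2: a chain inequality.} Each $Y_{ab}$ is a ratio of two
determinants, and both are affine in every $z_e$. By Eq.\
(\ref{eq-anti}), the logarithmic derivative of either one with respect
to $z_e$ exceeds $K/2$ in modulus with probability at most
$CK^{-\kappa}$. Take for $K$ a sufficiently large fixed power of $L$.
With probability tending to $1$, we then have
$|\partial Y_{ab}/\partial z_e|\le K|Y_{ab}|$ for all $N^4$ choices of
$a,b,e$. Computing the derivative for $e=(a',b')$ gives
\begin{equation}
\label{eq-chain}
  k_{a'b'}\,|Y_{ab'}|\,|Y_{a'b}|\le K\,|Y_{ab}|
  \qquad\mbox{for all } a,a',b,b' .
\end{equation}
A related supermultiplicativity of Green functions was used on trees in
Ref.\ \cite{Aiz13}.

{\it Step 3: concentration.} Let $S$ be a set with equally many sites
in $A$ and $B$. Let $f(S)=\log|\det X^S|$, where $X^S$ is $X$ with the
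rows and columns in $S$ deleted. Given all other rows, $\det X^S$ is a
linear form $\sum_ep_ez_e$ in the variables of one row. The variable
$Z=f(S)-\log\max_e|p_e|$ obeys $Z\le\log N$ and, by Eq.\
(\ref{eq-anti}), $\Pro(Z\le-s)\le C_0e^{-\kappa s}$. Hence the
conditional mean of $\exp(|Z|/\log N)$ is bounded.

Now reveal the rows one at a time. By Jensen's inequality, each
martingale difference $g_i$ of $f(S)$ also has a bounded conditional
mean of $\exp(|g_i|/\log N)$. Expanding the exponential shows that the
conditional mean of $e^{\theta g_i}$ is at most
$\exp(C\theta^2\log^2N)$ for $|\theta|\le1/\log N$. Therefore
\begin{equation}
\label{eq-ld}
  \Pro\big(|f(S)-\Ex f(S)|>\Delta\big)\le
  2\exp\Big(-\frac{c\Delta^2}{N\log^2N}\Big)
  \qquad\mbox{for } 0<\Delta\le N .
\end{equation}
We choose
\begin{equation}
  \Delta=L^dm^{-1/2}\log^3L,\qquad j_0=L^dm^{-1}\log L .
\end{equation}
Let ${\cal S}$ consist of the empty set and of all $S$ as above that
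are made of a cube $\Lambda_R(z)$, some of its neighbors, and at most
$j_0$ further sites. Then
$\log|{\cal S}|\le C(\log L+R^{d-1}+j_0\log L)\le CL^dm^{-1}\log^2L$,
while the exponent in Eq.\ (\ref{eq-ld}) is of order
$L^dm^{-1}\log^4L$. With probability tending to $1$,
\begin{equation}
\label{eq-conc}
  |f(S)-\Ex f(S)|\le\Delta\qquad\mbox{for all } S\in{\cal S}.
\end{equation}

The mean $\Ex f(S)$ is invariant under permutations of the axes and
under all translations of $S$. This includes those that exchange $A$
and $B$, which in distribution only replace $X$ by its adjoint. As in
Lemma 2, $\Ex f(\emptyset)\ge-CN$.

The rest of the proof is deterministic. We assume Eqs.\
(\ref{eq-pair}), (\ref{eq-chain}) and (\ref{eq-conc}) and derive a
contradiction.

{\it Step 4: the potential.} We have $\psi_A=YX\psi_A$ and
$\|X\psi_A\|\le(N+2)\eta$. Hence $|Y_{a_0b'}|\ge e^mL^{-C}$ for some
$b'$. Likewise $\psi_B=Y^\dagger X^\dagger\psi_B$ gives
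$|Y_{a'b_0}|\ge e^mL^{-C}$ for some $a'$. Since $k_{a'b'}\ge e^{-m}$,
Eq.\ (\ref{eq-chain}) yields $|Y_{a_0b_0}|\ge e^mL^{-C}$. Define
\begin{equation}
  u(a)=\log|Y_{ab_0}|,\qquad
  u(b)=\max_a\,[u(a)+\log k_{ab}],\qquad
  \sigma_{ab}=u(b)-u(a)-\log k_{ab}\ge0 .
\end{equation}
On lattice bonds $\sigma_{ab}=|u(b)-u(a)|$. Equation (\ref{eq-chain})
shows that $|Y_{ab}|\le Ke^{u(a)-u(b)}$ for all $a,b$. In particular
$u(b_0)\le\log K$.

The rescaled matrix $\tilde X_{ba}=e^{-u(b)}X_{ba}e^{u(a)}$ has entries
of modulus at most $e^{-\sigma_{ab}}$. Its inverse $\tilde Y$ has
entries of modulus at most $K$, so $\|\tilde Y\|\le KN$. Delete from
$\tilde X$ all entries with $\sigma_{ab}>\log(2KN^2)$. This changes it
by at most $1/(2KN)$ in norm, so it stays invertible. Hence the
remaining pairs contain a perfect matching $\mu$ of $A$ with $B$. For
$h=C\log L$ with $C$ large enough, we thus have
\begin{equation}
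  u(a_0)\ge m-h,\qquad u(b_0)\le h,\qquad
  \sigma_e\le h\quad\mbox{for } e\in\mu .
\end{equation}
From $\sigma\ge0$ we get $u(a)\le u(b_0)+m\le m+h$ for all $a$, and
$u(b)\ge u(a_0)-m\ge-h$ for all $b$. A long pair in $\mu$ has
$u(a)-u(b)\ge m-h$. Therefore
\begin{equation}
\label{eq-long}
  u(b)\le2h\quad\mbox{and}\quad u(a)\ge m-2h
  \qquad\mbox{for every long pair }(a,b)\in\mu .
\end{equation}

{\it Step 5: the potential drops across a large surface.} Let
$A_0=\{a_0\}$, and let $A_{i+1}$ be the set of $\mu$-partners of all
lattice neighbors of $A_i$. Note that $(R+1)h\le m/3$. We claim that
for $i\le R$ we have $u\ge m-(i+1)h$ on $A_i$ and
$A_i\subset\Lambda_{2i}(a_0)$. Indeed, a neighbor $b$ of $a\in A_i$ has
$u(b)\ge u(a)>2h$. By Eq.\ (\ref{eq-long}) its partner $a'$ is a
lattice neighbor, and $u(a')\ge u(b)-h$.

On each line parallel to a given axis that meets $A_i$, there is at
least one more neighbor of $A_i$ than there are points of $A_i$. By the
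Loomis-Whitney inequality \cite{Loo49}, some axis has at least
$|A_i|^{1-1/d}$ such lines. Hence $|A_{i+1}|\ge|A_i|+|A_i|^{1-1/d}$,
and $|A_R|\ge cR^d$.

The same construction from $b_0$, using the second inequality in Eq.\
(\ref{eq-long}), gives a set $B_R\subset\Lambda_{2R}(b_0)$ with
$|B_R|\ge cR^d$ on which $u\le(R+1)h$. Both sets lie in
$\Lambda_{3R}(a_0)$, with $u\ge2m/3$ on the first and $u\le m/3$ on the
second. Join every site of $A_R$ to every site of $B_R$ by changing the
coordinates one after another. Along each path $\sigma$ sums to at
least $m/3$, and each bond lies on at most $CR^{d+1}$ paths. The sum
over the lattice bonds of the cube therefore obeys
\begin{equation}
\label{eq-lower}
  \Sigma:=\sum_{{\rm short}\ e\,\subset\,\Lambda_{3R}(a_0)}\sigma_e
  \ \ge\ c\,mR^{d-1}.
\end{equation}

{\it Step 6: such a drop is impossible.} Let $U=\Lambda_R$. The terms of
$\det X$ correspond to perfect matchings. Group them by the set $F$ of
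their pairs that touch $U$, and let $S_F$ be the set of sites covered
by $F$. There are at most $N^{|U|}$ groups. Hence some $F$, with $j$
long pairs say, satisfies
\begin{equation}
\label{eq-best}
  f(S_F)-jm\ \ge\ f(\emptyset)-|U|\log N .
\end{equation}
Each row of $X$ has absolute sum at most $2d+1$, so $f(S_F)\le CN$.
Also $f(\emptyset)\ge-CN$ by Eq.\ (\ref{eq-conc}). It follows that
$jm\le CL^d$. Thus $j\le j_0$ and $S_F\in{\cal S}$.

Let $\gamma$ be a cyclic permutation of the axes followed by a
translation. Equation (\ref{eq-conc}) and the invariance of $\Ex f$
give $f(S_{\gamma F})\ge f(S_F)-2\Delta$. By Jacobi's identity,
$\exp[f(S_{\gamma F})-f(\emptyset)]$ is the modulus of the minor of $Y$
on $S_{\gamma F}$. Writing this minor in terms of $\tilde Y$, and using
$|F|\le|U|$, we get
\begin{equation}
  f(S_{\gamma F})-f(\emptyset)\ \le\
  |U|\log(KN)+jm-\sum_{e\in\gamma F}\sigma_e .
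\end{equation}
Together with Eq.\ (\ref{eq-best}), this shows for every $\gamma$ that
\begin{equation}
\label{eq-shift}
  \sum_{e\in\gamma F}\sigma_e\ \le\ 2\Delta+CR^d\log L .
\end{equation}

We sum Eq.\ (\ref{eq-shift}) over the $d(10R+1)^d$ maps $\gamma$ whose
translation vector lies in $\Lambda_{5R}(a_0)$. Since $j_0=o(R^d)$, the
set $F$ has at least $|U|/2-j_0\ge R^d/2$ short pairs. Each of them is
carried onto any given bond of $\Lambda_{3R}(a_0)$ by one of these
maps. So every such bond is counted at least $R^d/2$ times, and
$\sigma\ge0$ implies
\begin{equation}
  \Sigma\ \le\ C\,(\Delta+R^d\log L).
\end{equation}
Here $R^d\log L=o(mR^{d-1})$ by the choice of $R$. Also
$\Delta=o(mR^{d-1})$, because Eq.\ (\ref{eq-scales}) gives
$d-\alpha/2<\alpha d$. This contradicts Eq.\ (\ref{eq-lower}) and
proves Lemma 3. $\square$

\medskip
\noindent{\bf Wave packets near the band center.}
In 1D, Markovi\'c and Schulz-Baldes \cite{Mar26} proved logarithmic
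spreading on finite chains by approximating the lowest eigenstate with
the exponential of a random walk. No such formula is available for
$d\ge2$. We show instead that strong localization would turn the vector
of Lemma 1 into a pair forbidden by Lemma 3. This gives the main
result.

{\it Theorem 2.} Let $2d/(2d+1)<\zeta<1$, let $L$ be sufficiently
large, and let $0\le W\le\delta\le\exp(-L^{6d})$. With probability at
least $3^{-d}/2$ there are a site $x\in\Lambda_L$ and an integer
$r\in[\sqrt L,L]$ such that
\begin{equation}
\label{eq-main}
  T_x(r)>\exp(-r^\zeta).
\end{equation}

{\it Proof.} Choose $\alpha<\zeta$ in Eq.\ (\ref{eq-scales}), and note
that $\sqrt L\le R\le L$. Put $P_0=P_{[-\delta,\delta]}$,
$s_0=\exp(-L^{3d})$ and
$n_x(s)=\langle x|s^2(s^2+H_0^2)^{-1}|x\rangle$. Lemma 2 gives
$\Ex\|P_0|x\rangle\|^2\le CL^{-6d}$. Applied to $H_0$ with
$s=\sqrt{s_0}$, it also gives $\Ex\,n_x(s_0)\le CL^{-3d}$. By Markov's
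inequality, with probability at least $1-CL^{-d/2}$,
\begin{equation}
\label{eq-dos}
  \|P_0|x\rangle\|^2\le L^{-9d/2}\quad\mbox{and}\quad
  n_x(s_0)\le L^{-3d/2}\qquad\mbox{for all } x\in\Lambda_L .
\end{equation}
So Eq.\ (\ref{eq-dos}), the event ${\cal E}_L$ and the conclusion of
Lemma 3 hold together with probability at least $3^{-d}/2$. Take $x$
and $\psi$ from ${\cal E}_L$, so that $\|\psi\|^2\le(2L+1)^d$. Suppose
that Eq.\ (\ref{eq-main}) fails at this $x$ for both $r=R$ and $r=L$.

We first show that $|x\rangle$ has weight at energies of order $\eta$
or less. The filter $\varphi(E)=\cos^L(E/8d)$ is an average of phases
$e^{-i\tau E}$ with $|\tau|\le L/8d$. It obeys
$|\varphi(E)|\le e^{-cL}$ for $E_0<|E|\le\|H\|$. Consider
\begin{equation}
  w(\tau)=\langle x|e^{-i\tau H}\varphi(H)|\psi\rangle .
\end{equation}
We have $\langle x|H_0^k|\psi\rangle=0$ for $1\le k\le L$, and
$\|\tau H_0\|\le L/4$ for the times that enter $\varphi$. Taylor's
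formula therefore gives $|w(0)-1|\le[(e/4)^L+LW]\,\|\psi\|=o(1)$. To
estimate $w'$, we split the spectrum into $I$, $[-\delta,\delta]$ and
the rest. On $I$ we use that $H_0\psi$ lives on the shell. For all
$\tau$ we obtain
\begin{equation}
  |w'(\tau)|\le 2d\,T_x(L)+(W+\delta+Ce^{-cL})\|\psi\|
  \le C\exp(-L^\zeta)=o(\eta).
\end{equation}
Hence
\begin{equation}
  \langle x|\eta(\eta+iH)^{-1}\varphi(H)|\psi\rangle
  =\int_0^\infty\eta e^{-\eta\tau}w(\tau)\,d\tau=1+o(1).
\end{equation}
Replacing $H$ by $H_0$ in the resolvent costs at most
$W\|\psi\|/\eta=o(1)$. The Cauchy-Schwarz inequality now gives
$n_x(\eta)\ge cL^{-d}$. By Eq.\ (\ref{eq-dos}) and the mean value
theorem in $\log s$, some $s_1\in[s_0,\eta]$ has
$s_1n_x'(s_1)\ge cL^{-4d}$.

Next we construct the two modes. In the decomposition
\begin{equation}
\label{eq-split}
  s(s+iH_0)^{-1}|x\rangle=\frac{s^2}{s^2+H_0^2}|x\rangle
  -\frac{isH_0}{s^2+H_0^2}|x\rangle ,
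\end{equation}
the first term lives on the sublattice of $x$ and has amplitude
$n_x(s)$ at $x$. The second lives on the other sublattice and has
squared norm $sn_x'(s)/2$. For $s\in[s_0,\eta]$ define
\begin{equation}
  v_s=s(s+iH)^{-1}P_I|x\rangle
     =\int_0^\infty se^{-s\tau}e^{-i\tau H}P_I|x\rangle\,d\tau .
\end{equation}
This vector differs from (\ref{eq-split}) in norm by at most
$W/s+\|P_0|x\rangle\|+s/E_0=o(L^{-2d})$. It satisfies $\|v_s\|\le1$,
$\|H_0v_s\|\le\eta+W$ and $|v_s(y)|\le Q(x,y)$.

Let $\psi_1$ be the restriction of $v_\eta$ to the sites of
$\Lambda_L(x)$ on the sublattice of $x$. Let $\psi_2$ be the
restriction of $v_{s_1}$ to the remaining sites of $\Lambda_L(x)$. Since
$H_0$ maps the two sublattices to orthogonal subspaces,
\begin{equation}
  \|H_0\psi_{1,2}\|\le\eta+W+2d\,T_x(L)\le2\eta .
\end{equation}
We have $|\psi_1(x)|\ge cL^{-d}$ and $\|\psi_2\|\ge cL^{-2d}$. The part
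of $\psi_2$ outside $\Lambda_R(x)$ has norm at most
$T_x(R)\le\exp(-R^\zeta)$. So $|\psi_2(y)|\ge L^{-3d}$ for some
$y\in\Lambda_R(x)$. The two vectors satisfy Eq.\ (\ref{eq-pair}), which
contradicts Lemma 3. $\square$

\medskip
\noindent{\bf Divergence of the decay length.}
In 1D the localization length diverges like $|\log|E||$ at $W=0$; see
Ref.\ \cite{Bis00} for data at small $W$ and Ref.\ \cite{Mar26} for an
account of the proofs. Theorem 2 has the following consequences in
every dimension.

{\it Corollary.} (a) Let $W=\delta=0$, $\zeta'>2d/(2d+1)$ and $p\ge0$.
Almost surely there is no finite $K$ with
\begin{equation}
\label{eq-sule}
  Q(x,y)\le K(1+|x|)^p\exp(-|x-y|^{\zeta'})
  \qquad\mbox{for all } x,y .
\end{equation}
Moreover $\sup_y\exp(|y|^{\zeta'})\,\Ex\,Q(0,y)=\infty$.

(b) Fix $K$ and $0<\beta<1/[18d(2d+1)]$. Let $\delta>0$ be sufficiently
small and $W\le\delta$. If $\Ex\,Q(0,y)\le Ke^{-|y|/\xi}$ for all $y$,
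then
\begin{equation}
\label{eq-xi}
  \xi\ \ge\ |\log\delta|^{\beta}.
\end{equation}

{\it Proof.} (a) Choose $\zeta<\zeta'$ in Theorem 2. The existence of
$K$ in Eq.\ (\ref{eq-sule}) is a translation-invariant event, so its
probability is $0$ or $1$. If it were $1$, the probability of the event
in Theorem 2 would tend to zero as $L\to\infty$. By Markov's inequality
the same would happen if the supremum were finite.

(b) Choose $\zeta$ with $\beta<(1-\zeta)/18d$, and put
$L=\lfloor|\log\delta|^{1/6d}\rfloor$. Suppose that
$\xi\le L^{(1-\zeta)/3}$. Then $|y|/\xi\ge2|y|^\zeta$ for all
$|y|\ge\sqrt L$. By Markov's inequality, the event in Theorem 2 has
probability at most
$KL(2L+1)^d\sum_{|y|\ge\sqrt L}\exp(-|y|^\zeta)=o(1)$, a contradiction.
Hence $\xi>L^{(1-\zeta)/3}\ge|\log\delta|^\beta$. $\square$

\medskip
\noindent{\bf Conclusion.}
We have proved that off-diagonal disorder of the form (\ref{eq-law})
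never produces exponential dynamical localization around $E=0$. The
result holds on the infinite lattice, in all dimensions and at all
disorder strengths, and it includes the random flux model. In this
sense the absence of localization seen at finite sizes in Refs.\
\cite{Bis00,Eil98,Cai99} persists at all scales. The known chiral
insulators fall outside the hypotheses: dimerized ensembles are not
invariant under all translations, and bond dilution violates Eq.\
(\ref{eq-law}).

Several stronger statements remain open. The length $\xi$ in Eq.\
(\ref{eq-xi}) describes averaged wave packets with a fixed prefactor.
It is not the transfer-matrix length, whose linear growth with $M$ in
2D we have not proved. Our power-law bound concerns the Green function.
For wave packets we exclude only exponential decay and stretched
exponential decay with exponent above $2d/(2d+1)$. Neither the
existence of extended states in 3D nor the critical exponents follow
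from these arguments.

\end{document}
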